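\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Cy}{\mathscr{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\ve}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Unique continuation at cylindrical singularities]{Unique continuation at cylindrical singularities:\\ Carleman estimates for the mean curvature flow}
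\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a mean curvature flow whose rescalings at a singular point converge to a round cylinder faster than every exponential is singular, at the same instant, on a whole disc of the axis. The convergence is then doubly exponential. The flow is not assumed to be a global graph, and it may be a weak one. The proof iterates a Carleman estimate along a sequence of paraboloids. As applications, we show that such singularities never occur for closed embedded surfaces in $\rr^3$, nor for closed mean convex hypersurfaces of any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In $\rr^{n+1}=\rr^{m+1}\times\rr^k$, with $m,k\ge1$, consider a mean curvature flow $\{M_t\}_{t<0}$ that develops at the origin, at time $0$, a singularity modelled on the cylinder
\[
\Cy=\sph^m(\sqrt{2m})\times\rr^k .
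\]
Put $s=-\log(-t)$. Larger and larger portions of the rescaled hypersurfaces $\Sigma_s=M_t/\sqrt{-t}$ are graphs over $\Cy$, and the graph function $u$ obeys an inequality of the form
\begin{equation}\label{eq:intro}
|\partial_su-Lu|\le q\,(|u|+|\nabla u|),
\end{equation}
where $L$ is the stability operator of $\Cy$. The singular time now sits at $s=+\infty$. The singularity is said to have \emph{infinite order} if $u=\CO(e^{-Ks})$ for every $K$. The \emph{unique continuation problem} asks whether this can happen for a flow other than the shrinking cylinder, and in particular for the flow of a closed hypersurface. At such a point no eigenfunction of $L$ would describe how the singularity forms.\smallskip

The answer depends on three pieces of information:
\begin{itemize}
\item the rate at which $u$ decays;
\item the size of the region where $u$ exists and $q$ is small;
\item the geometry of the flow outside that region.
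\end{itemize}

When the model is compact, the last two items play no role and the problem is settled. Strehlke, \cite{St}, proved that only the shrinking sphere converges to the sphere faster than every exponential. Martin-Hagemayer and \v{S}e\v{s}um, \cite{MS}, treated all closed shrinkers, and Kotschwar, \cite{Ko}, obtained the analogue for the Ricci flow.

For cylinders, the limit $\Cy$ is unique by the work of Colding and Minicozzi, \cite{CM2}. The asymptotic analysis of Sun and Xue, \cite{SX}, and of Sun, Wang and Xue, \cite{SWX}, leaves three alternatives: $u$ decays like $1/s$, or at a definite exponential rate, or faster than every exponential. The first two occur; see \cite{AV} for arbitrarily large exponential rates. The third is expected to be rigid. The best result in this direction that we know of is due to Huang and Zhao, \cite{HZ}. They prove that $u\equiv0$ if $\Sigma_s$ is a graph with small gradient over the \emph{whole} cylinder. They also construct non-trivial incomplete flows of infinite order, so that some global assumption is needed. A closed hypersurface is never a global graph over $\Cy$, and their theorem leaves this case open.\smallskip

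The purpose of this paper is to remove the graphical assumption. We first prove a local result, Theorem \ref{th:local}, valid for weak flows in every dimension. Near a singularity of infinite order, the flow is a graph over the shrinking cylinder in a space-time neighbourhood of \emph{fixed} size, and $u=\CO(e^{-c/|t|})$ there. Hence a whole disc of the axis becomes singular at time $0$. We then follow this disc up to its boundary, and we find that \emph{there are no singularities of infinite order}
\begin{itemize}
\item for closed embedded surfaces in $\rr^3$, Corollary \ref{cor:surfaces};
\item for closed mean convex hypersurfaces in $\rr^{n+1}$, at any singular time and for every $m,k\geq 1$, Corollary \ref{cor:meanconvex}.
\end{itemize}
The first statement relies on the multiplicity one theorem of Bamler and Kleiner, \cite{BK}. For $n\ge3$ and without any convexity, we obtain the local result and its consequences in Section \ref{section:examples}, but not the global one.\smallskip

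Our starting point is the approach of De Ponti, Pigola and Veronelli, \cite{DPV}, to unique continuation at infinity. They regard an end as a cylinder over a fixed section, conjugate the operator with a radial weight, expand a square, and keep track of how the resulting \emph{Carleman estimate} depends on the weight. Letting the weight diverge, they show for instance that a minimal graph over a hyperbolic end cannot approach a slice faster than every exponential, unless it lies in the slice. We use this scheme twice: once with $s$ as the radial variable, and once along the axis of a shrinker.

The new difficulty is that the end on which \eqref{eq:intro} holds is not given in advance, but has to be produced by the estimate itself. The weight $e^{K(s-\s)-|y|^2/8}$ exceeds $1$ on the paraboloid $\{|y|^2\le 8K(s-\s)\}$. The Carleman estimate turns a rough bound on this paraboloid into a very strong one on a slightly smaller paraboloid. One unit of rescaled time dilates $y$ by $\sqrt e$, and so it carries the paraboloid with parameters $(K,\s)$ exactly onto the one with parameters $(eK,\s+1)$. The two steps can be repeated with summable losses. As a result $Ke^{-\s}$, which measures the squared width of the paraboloid before rescaling, stays bounded from below.\smallskip

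Several ingredients come from elsewhere. Gaussian weights, and the principle that vanishing at one point spreads in space at a fixed time, belong to the linear parabolic theory of Poon, \cite{Po}, Escauriaza and Fern\'andez, \cite{EF}, and Alessandrini and Vessella, \cite{AlV}. Alternating an improvement of the graph with an extension of its domain is the strategy of Colding, Ilmanen and Minicozzi, \cite{CIM, CM2}. The rigidity of cylindrical ends of shrinkers is due to L. Wang, \cite{Wa}; we reprove the easy case that we need. Related phenomena were studied by Herrero and Vel\'azquez, \cite{HV}, for the semilinear heat equation, and by Sz\'ekelyhidi, \cite{Sz}, for minimal hypersurfaces with cylindrical tangent cones.

\section{Notation}\label{section:notation}

\subsection{Flows}
We fix $m,k\ge1$ and $n=m+k$. Points of $\rr^{m+1}\times\rr^k$ are written $(x,z)$ before rescaling and $(x,y)$ after rescaling. The \emph{axis} is $\{0\}\times\rr^k$.

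By a \emph{flow} we mean an integral $n$-dimensional Brakke flow $\M=\{\mu_t\}$ in $\rr^{n+1}$, defined on a time interval with right endpoint $0$, with two further properties. It has bounded area ratios, $\mu_t(B_r(p))\le\lambda r^n$. It is unit-regular, that is, smooth in a space-time neighbourhood of every point of Gaussian density one. Smooth flows of closed embedded hypersurfaces are examples. The singular time under study is always translated to $0$, and it need not be the first one. The letters $c,C$ denote positive constants depending only on $n$ and $\lambda$, unless a subscript indicates otherwise.

For $z\in\rr^k$ we write $X_z$ for the space-time point $((0,z),0)$, and
\[
\Theta(X_z,r)=(4\pi r^2)^{-n/2}\int e^{-|p-(0,z)|^2/4r^2}\,d\mu_{-r^2}(p),\qquad \Theta(X_z)=\lim_{r\to0}\Theta(X_z,r).
\]
The density of the shrinking cylinder $\sqrt{-t}\,\Cy$ at the origin is denoted by $\Theta_\Cy$. It is larger than $1$. We shall use the following standard facts.
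\begin{enumerate}[(F1)]
\item \emph{Monotonicity}, \cite{Hu, I2}. The ratio $\Theta(X_z,r)$ is non-decreasing in $r$ and continuous in $z$. If it is constant in $r$, the flow shrinks self-similarly about $X_z$.
\item \emph{Compactness and regularity}, \cite{Br, I1, W2, SW}. A sequence of flows with the same $\lambda$ subconverges to a flow, as measures at every time. The ratios $\Theta(X_z,r)$ converge, and the density is upper semicontinuous. The convergence is smooth wherever the limit is smooth with multiplicity at most one.
\item \emph{Avoidance}, \cite{I1}. The support of a flow stays inside the level set flow of its initial support. In particular, if the closed ball of radius $\sqrt{-2nt'}$ about $p$ misses the support at time $t'$, then $p$ misses the support at all times in $[t',0)$.
\item \emph{Pseudolocality}, \cite[Theorem 1.5 and Remark 1.6]{INS}. For every $\eta>0$ there are $\ve,\delta>0$ with the following property. Suppose that, in a unit cylinder centred on its support, $\mu_{t'}$ is a multiplicity one graph with Lipschitz constant less than $\ve$. Then, for $t'\le t<t'+\delta^2$ and in the concentric cylinder of size $\delta$, the flow is a graph with Lipschitz constant less than $\eta$ and height at most $\eta\delta$.
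\end{enumerate}

A \emph{blow-up limit} of $\M$ is a limit of parabolic rescalings about points $(p_j,0)$ at scales $r_j\to0$. By a diagonal argument, a blow-up limit of a blow-up limit of $\M$ is again a blow-up limit of $\M$.

\subsection{Functions}
Points of $\Cy$ are written $(\omega,y)$, with $\omega\in\sph^m(\sqrt{2m})$. The graph of a function $u$ is the set where $|x|=\sqrt{2m}+u(\omega,y)$ and $x$ has the direction of $\omega$. We put
\[
d\gamma=e^{-|y|^2/4}d\mu_\Cy,\qquad L=\Delta_\Cy-\tfrac12\,y\cdot\nabla_y+1 .
\]
The norm of $L^2(\Cy,\gamma)$ is $\|\cdot\|$, and $\|\cdot\|_\loc$ is the same norm restricted to $\{|y|\le1\}$. The operator $-L$ is self-adjoint with discrete spectrum. Its eigenfunctions are products of spherical harmonics and Hermite polynomials, and its eigenvalues are
\begin{equation}\label{eq:spectrum}
\frac{j(j+m-1)}{2m}+\frac\ell2-1\ \in\ \frac1{2m}\zz\cap[-1,+\infty),\qquad j,\ell=0,1,2,\dots
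\end{equation}

Let $\Sigma_s$ be the dilation of $\mu_{-e^{-s}}$ by the factor $e^{s/2}$. A constant $\Lambda\ge10\sqrt n$ will be fixed in Lemma \ref{lem:persistence}. We call $(s,y)$ \emph{graphical} if it has a neighbourhood $J\times U$ such that, for times in $J$, the rescaled flow in $\{|x|<\Lambda\}\times U$ is the multiplicity one graph of a smooth function $u$. At such points we set
\[
[u](s,y)=\max_\omega\big(|u|+|\nabla u|+|\nabla^2u|\big)(s,\omega,y).
\]
At all other points we set $[u]=+\infty$. Thus a bound on $[u]$ includes the assertion that the flow is a graph.

Before rescaling, the radius $r=|x|$ of a graphical flow solves a quasilinear parabolic equation
\begin{equation}\label{eq:radial}
\partial_tr=a^{ij}(r,\nabla r)\nabla_{ij}r+b(r,\nabla r),
\end{equation}
whose coefficients are smooth for $r>0$ and do not depend on $z$ or $t$. Rescaling adds the linear term $\frac12(r-y\cdot\nabla_yr)$. Expanding about $r=\sqrt{2m}$ we get
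\[
\partial_su=Lu+q^{ij}(u,\nabla u)\nabla_{ij}u+q(u,\nabla u),
\]
where $q^{ij}$ vanishes at $(0,0)$ and $q$ vanishes there to second order. Therefore
\begin{equation}\label{eq:ineq}
|\partial_su-Lu|\le C\,[u]\,(|u|+|\nabla u|)\qquad\text{wherever }[u]\le1 .
\end{equation}

\begin{definition}
The origin is a singularity of infinite order if $\Sigma_s\to\Cy$ with multiplicity one as $s\to+\infty$, and
\[
\|u(s)\|_\loc=\CO(e^{-Ks})\qquad\text{for every }K>0 .
\]
We let $Z(\M)$ be the set of those $z\in\rr^k$ for which the same holds after translating $X_z$ to the origin.
\end{definition}

By (F2), the convergence $\Sigma_s\to\Cy$ is smooth on compact sets, so the definition makes sense. The decay is required only on one fixed compact piece of the cylinder. Any cylindrical singularity can be brought to this position by a rigid motion and a time translation.

\section{A local unique continuation result}

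The next theorem is the core of the paper. Its direct consequences are collected in Section \ref{section:examples} and the global ones in Section \ref{section:applications}.

\begin{theorem}\label{th:local}
There are $\ve_0,c_0>0$, depending only on $n$ and $\lambda$, with the following property. Let $\M$ be a flow defined on $[-r^2,0)$ such that $0\in Z(\M)$ and
\begin{equation}\label{eq:ratio}
\Theta(X_0,r)\le\Theta_\Cy+\ve_0 .
\end{equation}
Put $\rho=c_0r$ and $U_\rho=\{|x|<2\sqrt m\,\rho,\ |z|<\rho\}$. Then, for every $t=-e^{-s}\in(-\rho^2,0)$, the restriction of $\mu_t$ to $U_\rho$ is the multiplicity one graph
\begin{equation}\label{eq:conclusion}
|x|=\sqrt{-t}\,\Big(\sqrt{2m}+u\big(s,\omega,z/\sqrt{-t}\big)\Big),\qquad |u|+|\nabla u|+|\nabla^2u|\le e^{-\rho^2/|t|}.
\end{equation}
In particular, $\{|z|<\rho\}\subset Z(\M)$.
\end{theorem}

\begin{remark}\label{rem:limit}
Condition \eqref{eq:ratio} holds for all small $r$, because $\Theta(X_0)=\Theta_\Cy$. Its only role is to give a uniform size to the neighbourhood. By the interior estimates of \cite{EH}, the description \eqref{eq:conclusion} with a fixed $\rho$ passes to limits of flows.
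\end{remark}

\begin{corollary}\label{cor:closed}
The set $Z(\M)$ is open. If $z$ lies in its closure and $\Theta(X_z)<\Theta_\Cy+\ve_0$, then $z\in Z(\M)$.
\end{corollary}

\begin{proof}
Openness is part of Theorem \ref{th:local}. For the second claim, choose $r$ with $\Theta(X_z,r)<\Theta_\Cy+\ve_0$. The same inequality holds at all $z'\in Z(\M)$ close to $z$. Hence $Z(\M)$ contains the balls of radius $c_0r$ about these points, and one of them contains $z$.
\end{proof}

\section{Carleman estimates}\label{section:Carleman}

We begin with two estimates for test functions, one in the direction of time and one in the direction of the axis. Afterwards we apply the first of them to the graph function of a flow.

\subsection{Compactly supported functions}

The functions in the first lemma need not vanish at the final time. This will allow us to work on finite time intervals, before we know that the graph exists for all times.

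\begin{lemma}\label{lem:carleman}
Let $\kappa\ge1$ belong to $\frac1{4m}+\frac1{2m}\zz$, and let $v\in C_c^\infty((-\infty,S]\times\Cy)$. Put
\[
\CN(v)=\sup_{s\le S}e^{2\kappa s}\|v\|^2+\frac1\kappa\int_{-\infty}^Se^{2\kappa s}\big(\|v\|^2+\|\nabla v\|^2\big)ds,\qquad
I(v)=\int_{-\infty}^Se^{2\kappa s}\|\partial_sv-Lv\|^2ds .
\]
Then
\begin{align}
\CN(v)&\le C\,\big(I(v)+\kappa\, e^{2\kappa S}\|v(S)\|^2\big),\label{eq:C1}\\
\CN(v)&\le C_\kappa\big(I(v)+e^{2\kappa S}\|v(S)\|_\loc^2\big).\label{eq:C2}
\end{align}
\end{lemma}

\begin{proof}
Let $V=e^{\kappa s}v$ and $D=-L-\kappa$, so that $e^{\kappa s}(\partial_sv-Lv)=V'+DV$. Expanding the square gives
\begin{equation}\label{eq:square}
I(v)=\int_{-\infty}^S\big(\|V'\|^2+\|DV\|^2\big)ds+\langle DV(S),V(S)\rangle .
\end{equation}
By \eqref{eq:spectrum}, the spectrum of $D$ lies in $[-\kappa-1,+\infty)$ and avoids $(-\frac1{4m},\frac1{4m})$. Consequently
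\[
\|V\|\le4m\|DV\|,\qquad \|\nabla V\|^2=\langle DV,V\rangle+(\kappa+1)\|V\|^2\le C\kappa\|DV\|^2 .
\]
Also $\|V(s)\|^2\le2\int_{-\infty}^S\|V\|\,\|V'\|$. Let $\Pi$ be the projection onto the negative eigenspaces of $D$. The last three inequalities and \eqref{eq:square} yield
\begin{equation}\label{eq:C0}
\CN(v)\le C\big(I(v)+\kappa\|\Pi V(S)\|^2\big),
\end{equation}
and \eqref{eq:C1} follows.

Identity \eqref{eq:square} also holds for $(1-\Pi)V$, and it shows that $\|(1-\Pi)V(S)\|^2\le4m\,I(v)$. The range of $\Pi$ is a finite dimensional space of analytic functions, so $\|\cdot\|_\loc$ is a norm on it. Hence
\[
\|\Pi V(S)\|\le C_\kappa\|\Pi V(S)\|_\loc\le C_\kappa\big(\|V(S)\|_\loc+\|(1-\Pi)V(S)\|\big).
\]
Inserting this into \eqref{eq:C0} proves \eqref{eq:C2}.
\end{proof}

The second lemma repeats the computation of \cite{DPV} on a straight half-cylinder, in the presence of a drift.

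\begin{lemma}\label{lem:axis}
Let $N$ be a closed manifold and let $\CL=\partial_y^2-\frac y2\partial_y+\Delta_N$. For every $\tau\ge1$ and every $v\in C_c^\infty(N\times(0,+\infty))$,
\begin{equation}\label{eq:C3}
\int\big(\tau^2v^2+|\nabla v|^2\big)e^{2\tau y}\le C\int(\CL v)^2e^{2\tau y},
\end{equation}
where the integrals are taken with respect to the product measure.
\end{lemma}

\begin{proof}
Put $w=e^{\tau y}v$, $F=\tau+\frac y4$ and $W=\tau^2+\frac{\tau y}2+\frac14$. Then $e^{\tau y}\CL v=\mathcal Sw+\mathcal Aw$, with
\[
\mathcal Sw=\partial_y^2w+\Delta_Nw+Ww,\qquad \mathcal Aw=-2F\partial_yw-\tfrac14w .
\]
We integrate by parts, using $F'=\frac14$ and $W'=\frac\tau2$. The terms containing $\Delta_N$ cancel, and
\[
2\int\mathcal Sw\,\mathcal Aw=\int(\partial_yw)^2+\int\tau Fw^2 .
\]
Thus $\int(\CL v)^2e^{2\tau y}$ bounds both $\int(\mathcal Sw)^2$ and $\int\tau Fw^2$. Since $\tau F\ge\tau^2$ and $W\le3\tau F$, it also bounds a multiple of $\int|\nabla w|^2=\int Ww^2-\int w\,\mathcal Sw$. To finish, note that $e^{\tau y}|\nabla v|\le|\nabla w|+\tau|w|$.
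\end{proof}

\subsection{Graph functions}

A first consequence is the special case of Wang's theorem, \cite{Wa}, that we need.

\begin{proposition}\label{prop:end}
Let $k=1$. Suppose that the graph of $u$ over $\Cy\cap\{y>y_0\}$ is a piece of a shrinker, and that $|u|+|\nabla u|+|\nabla^2u|\le e^{-ay^2}$ for some $a>0$. Then $u=0$ for all large $y$.
\end{proposition}

\begin{proof}
A shrinker is a stationary rescaled flow. Hence \eqref{eq:ineq} gives $|\CL u|\le C|u|+Ce^{-ay^2}|\nabla u|$. Let $\xi(y)$ vanish for $y\le y_1$ and equal $1$ for $y\ge y_1+1$. Because of the Gaussian decay, \eqref{eq:C3} extends to $v=\xi u$. If $y_1$ is large and $\tau\gg1$, the part of the right-hand side coming from $\{y\ge y_1+1\}$ is absorbed by the left-hand side. What remains is
\[
\tau^2\int_{\{y\ge y_1+1\}}u^2e^{2\tau y}\le C_u\,e^{2\tau(y_1+1)},
\]
with $C_u$ independent of $\tau$. Now let $\tau\to+\infty$.
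\end{proof}

We return to the time dependent problem. For $K>0$ and $\s\in\rr$ define
\[
\phi=\phi_{K,\s}=K(s-\s)-\frac{|y|^2}8,\qquad P(K,\s)=\{(s,y):\phi\ge0\}.
\]
The estimate we aim for, at a given time $s\geq\s$, is
\begin{equation}\label{eq:decay}
\int_{\{\phi\ge1\}}u(s)^2\,d\gamma\le B^2e^{-2(K-2)(s-\s)} .
\end{equation}

\begin{proposition}\label{prop:decay}
There is $K_1=K_1(n,\lambda)\ge 8$ such that the following statements hold for every $K\ge K_1$.
\begin{enumerate}[a)]
\item There are $\ve_K\in(0,1/K]$ and $B_K\ge1$, independent of the flow, of $\s$ and of $S$, with this property. If $S\ge\s+1$, if $[u]\le\ve_K$ on $P(K,\s)\cap\{s\le S\}$, and if $e^{K(S-\s)}\|u(S)\|_\loc\le1$, then \eqref{eq:decay} holds with $B=B_K$ for all $s\in[\s,S]$.
\item If $[u]\le1/K$ on $P(K,\s)$ and
\begin{equation}\label{eq:terminal}
e^{2Ks}\int_{\{\phi\ge0\}}u(s)^2\,d\gamma\to0\qquad\text{as }s\to+\infty,
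\end{equation}
then \eqref{eq:decay} holds with $B=K^n$ for all $s\ge\s$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may take $\s=0$. Choose $\kappa\in[K-2,K-1]$ as in Lemma \ref{lem:carleman}. Fix a smooth $\zeta:\rr\to[0,1]$ which vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,+\infty)$. Suppose that $[u]\le\ve\le1$ on $P(K,0)\cap\{s\le S\}$, and let $v=\zeta(\phi)u$. Then $v\in C_c^\infty((-\infty,S]\times\Cy)$.

On $P(K,0)$ we have $|y|^2\le8Ks$. Therefore $\partial_s\phi$, $|\nabla\phi|^2$, $y\cdot\nabla_y\phi$ and $\Delta\phi$ are all bounded in absolute value by $CK(1+s)$. By \eqref{eq:ineq},
\[
|\partial_sv-Lv|\le C\ve\,(|v|+|\nabla v|)+CK(1+s)\,\mathbf 1_{\{0\le\phi\le1\}} .
\]
On $\{0\le\phi\le1\}$ the total weight is
\[
e^{2\kappa s-|y|^2/4}=e^{2\phi-2(K-\kappa)s}\le e^{2-2s},
\]
and the time $s$ slice of this set has volume at most $C(Ks)^{k/2}$. It follows that
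\begin{equation}\label{eq:source}
I(v)\le C\ve^2K\,\CN(v)+CK^{2+k/2}.
\end{equation}

For a), insert \eqref{eq:source} into \eqref{eq:C2}, and take $\ve_K$ so small that the term $\CN(v)$ is absorbed. We get $\CN(v)\le B_K^2$, which implies \eqref{eq:decay} because $\kappa\ge K-2$.

For b), insert \eqref{eq:source} with $\ve=1/K$ into \eqref{eq:C1}. The term $\CN(v)$ is absorbed as soon as $K_1$ is large. By \eqref{eq:terminal}, the boundary term disappears as $S\to+\infty$. Hence
\[
\sup_se^{2\kappa s}\|v(s)\|^2\le CK^{2+k/2}\le K^{2n},
\]
after enlarging $K_1$ once more.
\end{proof}

\section{Proof of the unique continuation result}

\subsection{Persistence of graphs}

The following lemma is the only place where we need the graph to be part of a flow without boundary.

\begin{lemma}\label{lem:persistence}
One can choose $\Lambda\ge10\sqrt n$, $\ve_1\in(0,1)$ and $R_1$, depending only on $n$ and $\lambda$, so that the following holds. Let $R\ge R_1$ and $\delta>0$. If
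\[
[u](s,y)\le\ve_1\quad\text{and}\quad|u(s,\cdot,y)|\le\delta\qquad\text{for }|y-y_0|\le R,
\]
then
\[
[u](s+1,\sqrt e\,y_0)\le C\big(\delta+e^{-cR^2}\big).
\]
\end{lemma}

\begin{proof}
By a parabolic rescaling we may assume $s=0$, that is, $t=-1$. The conclusion then concerns the unrescaled flow near $z=y_0$ and $t=-1/e$.

We claim that $\Lambda$ and $\ve_1$ can be chosen with the following property. Suppose that $\mu_{-1}$ is a graph over $\Cy$ with $C^1$ norm at most $\ve_1$ in $\{|x|<\Lambda,\ |z-z_1|<\Lambda\}$. Then, for $t\in[-1,-\frac13]$, the flow in $\{|x|<5\sqrt n,\ |z-z_1|<1\}$ is a smooth multiplicity one graph
\[
|x|=\sqrt{-2mt}+w,\qquad |w|+|\nabla w|\le\tfrac1{10}.
\]
If not, take counterexamples with $z_1=0$, $\Lambda\to+\infty$ and $\ve_1\to0$. By (F4), applied at a small fixed scale, and by (F3), the assertion holds on an initial time interval whose length does not depend on the counterexample. A limit flow starts from $\Cy$, and by (F3) it is supported on the shrinking cylinder. It has multiplicity one for a short time, and by unit-regularity it keeps multiplicity one until $t=0$. By (F2) the convergence is smooth on the rest of $[-1,-\frac13]$. This contradiction proves the claim.

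Take $R_1\ge4\Lambda$. The claim applies to every $z_1$ with $|z_1-y_0|\le R/2$. Moreover, by (F3), no point with $4\sqrt n\le|x|\le\frac23\Lambda$ and $|z-y_0|\le R/2$ is reached by the flow. Since $e^{-1/2}<\frac23$, the point $(1,\sqrt e\,y_0)$ is graphical.

Both $\sqrt{-2mt}+w$ and $\sqrt{-2mt}$ solve \eqref{eq:radial}. Hence $w$ solves a linear, uniformly parabolic equation
\[
\partial_tw=a^{ij}\nabla_{ij}w+b^i\nabla_iw+b^0w\qquad\text{on }\{|z-y_0|\le R/2\}\times[-1,-\tfrac13],
\]
whose coefficients are bounded by a constant $C$. There is $C_1=C_1(n,\lambda)$ such that, for every $\beta\ge1$, the function
\[
\delta e^{C_1(t+1)}+\exp\Big(C_1\beta^2(t+1)+\beta\sqrt{1+|z-y_0|^2}-\beta R/2\Big)
\]
is a supersolution. It dominates $|w|$ on the parabolic boundary, and hence everywhere. Choose $\beta=R/(8C_1)$, with $R_1$ large. We obtain $|w|\le C(\delta+e^{-cR^2})$ for $|z-y_0|\le1$. Away from $t=-1$ the coefficients have bounded derivatives, by \cite{EH}. The interior Schauder estimates now give the same bound for $\nabla w$ and $\nabla^2w$ at $z=y_0$, $t=-1/e$.
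\end{proof}

From now on we assume, as we may, that $K_1\ge1/\ve_1$. We combine Lemma \ref{lem:persistence} with the integral bound \eqref{eq:decay}.

\begin{lemma}\label{lem:transport}
Let $K\ge K_1$. Suppose that $[u]\le1/K$ on the time $s$ slice of $P(K,\s)$, and that \eqref{eq:decay} holds at time $s$. If $R\ge R_1$, $h\ge1$ and
\begin{equation}\label{eq:room}
(|y_0|+R+1)^2\le8(K-2)(s-\s)-8h,
\end{equation}
then
\[
[u](s+1,\sqrt e\,y_0)\le C\big(Be^{-h}\big)^{\frac2{n+2}}+Ce^{-cR^2}.
\]
\end{lemma}

\begin{proof}
For $|y-y_0|\le R+1$, condition \eqref{eq:room} gives $\phi\ge h\ge1$ and $e^{|y|^2/4}\le e^{2(K-2)(s-\s)-2h}$. By \eqref{eq:decay},
\[
\int_{\{|y-y_0|\le R+1\}}u(s)^2\,d\mu_\Cy\le B^2e^{-2h}.
\]
Let $p\in\Cy$ be a point with $|y-y_0|\le R$. Since $|u|$ and $|\nabla u|$ are at most $1$, we have $|u|\ge|u(p)|/2$ on the geodesic ball of radius $|u(p)|/2$ about $p$. Thus $|u(p)|^{n+2}\le CB^2e^{-2h}$, and Lemma \ref{lem:persistence} applies.
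\end{proof}

\subsection{The iteration}

In this subsection $0\in Z(\M)$. We consider the property
\[
\G(K,\s):\qquad [u]\le1/K\quad\text{on }P(K,\s).
\]
It persists if $\s$ is increased. First we show that it holds for every $K$, with no control on $\s$.

\begin{lemma}\label{lem:start}
For every $K\ge K_1$ there is $\s$ such that $\G(K,\s)$ holds, and \eqref{eq:decay} holds with $B=B_K$ for all $s\ge\s$.
\end{lemma}

\begin{proof}
Let $T\ge2$ be a large number, to be chosen in terms of $K$, $n$ and $\lambda$ only. Since $0\in Z(\M)$, we can take $\s\ge0$ so large that
\begin{itemize}
\item $[u]\le\ve_K$ on $P(K,\s)\cap\{s\le\s+T\}$;
\item $e^{K(S-\s)}\|u(S)\|_\loc\le1$ for all $S\ge\s$.
\end{itemize}
Assume that $[u]\le\ve_K$ on $P(K,\s)\cap\{s\le S\}$ for some $S\ge\s+T$. By Proposition \ref{prop:decay} a), estimate \eqref{eq:decay} holds up to time $S$ with $B=B_K$.

Let $(s+1,\sqrt e\,y_0)\in P(K,\s)$ with $s\in[S-1,S]$, and put $\ell=s-\s\ge T-1$. Since $8/e<3$, for large $T$ we have
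\[
|y_0|^2\le\tfrac8eK(\ell+1)\le3K\ell .
\]
Then \eqref{eq:room} holds with $R+1=(2-\sqrt3)\sqrt{K\ell}$ and $h=K\ell/4$, because $K\ge8$. If $T$ is large, Lemma \ref{lem:transport} gives $[u](s+1,\sqrt e\,y_0)\le\ve_K$. So our assumption holds with $S+1$ in place of $S$, and the lemma follows by induction.
\end{proof}

The next step is quantitative. Its constants do not depend on those of Lemma \ref{lem:start}.

\begin{lemma}\label{lem:step}
There is $K_2=K_2(n,\lambda)\ge K_1$ with the following property. If $K\ge K_2$ and $\G(K,\s)$ holds, then \eqref{eq:decay} holds with $B=K^n$ for all $s\ge\s$, and so does $\G(K',\s')$, where
\[
K'=e\,\big(1-2K^{-1/4}\big)K\ge2K,\qquad \s'=\s+1+2K^{-1/2}\le\s+2 .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:start} with $K+3$ in place of $K$, and call $\tilde\s$ the resulting time. For large $s$, the slice of $P(K,\s)$ lies in $\{\phi_{K+3,\tilde\s}\ge1\}$. Therefore the integral in \eqref{eq:terminal} is $\CO(e^{-2(K+1)s})$. Proposition \ref{prop:decay} b) now gives \eqref{eq:decay} with $B=K^n$.

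Put $\eta=K^{-1/4}$. A point $(s+1,\sqrt e\,y_0)$ belongs to $P(K',\s')$ exactly when
\[
|y_0|^2\le8(1-2\eta)K\big(s-\s-2K^{-1/2}\big).
\]
For large $K$ we have $(1+\eta)(1-2\eta)K\le K-2$. Hence, at such a point,
\begin{align*}
\big(|y_0|+K^{1/8}\big)^2&\le(1+\eta)|y_0|^2+(1+\eta^{-1})K^{1/4}\\
&\le8(K-2)\big(s-\s-2K^{-1/2}\big)+2K^{1/2}\\
&\le8(K-2)(s-\s)-8K^{1/2}.
\end{align*}
This is \eqref{eq:room} with $R+1=K^{1/8}$ and $h=K^{1/2}$. By Lemma \ref{lem:transport},
\[
[u](s+1,\sqrt e\,y_0)\le C\big(K^ne^{-\sqrt K}\big)^{\frac2{n+2}}+Ce^{-cK^{1/4}}\le\frac1{K'},
\]
provided $K_2$ is large.
\end{proof}

We now fix $K_*\ge\max\{K_2,2e^4\}$ so large that
\begin{equation}\label{eq:product}
\prod_{j\ge0}\Big(1-2(2^jK_*)^{-1/4}\Big)\exp\Big(-2(2^jK_*)^{-1/2}\Big)\ge\frac12 .
\end{equation}

\begin{proposition}\label{prop:iteration}
There is $c_1=c_1(n,\lambda)>0$ such that, if $0\in Z(\M)$ and $\G(K_*,\s)$ holds, then the description \eqref{eq:conclusion} is valid in $U_\rho$ with $\rho=c_1e^{-\s/2}$.
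\end{proposition}

\begin{proof}
After a parabolic rescaling, $\s=0$. Starting from $(K_*,0)$, Lemma \ref{lem:step} produces pairs $(K^{(j)},\s_j)$ for which $\G(K^{(j)},\s_j)$ holds. They satisfy $K^{(j)}\ge2^jK_*$ and $1\le\s_{j+1}-\s_j\le2$. By \eqref{eq:product},
\[
K^{(j)}e^{-\s_j}\ge K_*/2\qquad\text{for all }j .
\]

Let $s\ge2$ and $|y|^2\le e^s$. Choose $j$ with $1\le s-1-\s_j\le3$, and write $K=K^{(j)}$. Then $K\ge\frac12K_*e^{s-4}\ge e^s$. We apply Lemma \ref{lem:transport} at time $s-1$, with
\[
y_0=y/\sqrt e,\qquad R+1=\sqrt K/2,\qquad h=K/2,\qquad B=K^n .
\]
Condition \eqref{eq:room} holds because $\frac94K\le4K-16$. We obtain
\[
[u](s,y)\le Ce^{-cK}\le C\exp(-ce^s).
\]
In the original variables, this says that for $|z|\le1$ and $-e^{-2}\le t<0$ the flow in $\{|x|<\Lambda\sqrt{-t}\}$ is a graph with $[u]\le Ce^{-c/|t|}$. If $\rho=c_1$ is small, this bound is at most $e^{-\rho^2/|t|}$ for all $|t|\le\rho^2$.

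It remains to see that $U_\rho$ contains no other part of the flow. Let $t\in(-\rho^2,0)$ and let $(x,z)\in U_\rho$ satisfy $|x|\ge\Lambda\sqrt{-t}$. Put $t'=-4|x|^2/\Lambda^2$, so that $-\rho^2\le t'<t$ and $|x|=\frac\Lambda2\sqrt{-t'}$. Since $\Lambda\ge10\sqrt n$ and $\rho$ is small, the closed ball of radius $\sqrt{-2nt'}$ about $(x,z)$ lies in
\[
\Big\{(x',z'):(\sqrt{2m}+1)\sqrt{-t'}<|x'|<\Lambda\sqrt{-t'},\ |z'|\le1\Big\}.
\]
This set misses the support of $\mu_{t'}$. By (F3), the point $(x,z)$ misses the support of $\mu_t$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:local}]
We may assume $r=1$. By Proposition \ref{prop:iteration}, it is enough to find $\ve_0$ and $T_0$, depending only on $n$ and $\lambda$, such that \eqref{eq:ratio} implies $\G(K_*,T_0)$. The last assertion of the theorem then follows by recentring \eqref{eq:conclusion} at $X_z$.

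Suppose that there are no such constants. Then there are flows $\M_i$ with $0\in Z(\M_i)$ and $\Theta(X_0,1)\le\Theta_\Cy+1/i$, for which $\G(K_*,i)$ fails. By Lemma \ref{lem:start}, we can find $\s_i>i$ such that $\G(K_*,\s_i)$ holds while $\G(K_*,\s_i-1)$ fails. Rescale parabolically so that $\s_i$ becomes $0$, and pass to a limit flow by (F2).

The limit is ancient, and its ratio $\Theta(X_0,\cdot)$ is constantly equal to $\Theta_\Cy$. By (F1) it is self-similar. By Proposition \ref{prop:iteration} and Remark \ref{rem:limit}, it satisfies \eqref{eq:conclusion} with $\rho=c_1$. Hence it is the shrinking cylinder with multiplicity one, and the convergence is smooth on compact subsets of $\{t<0\}$. In particular, for large $i$, the graph function $u_i$ of the rescaled flow $\M_i$ satisfies
\[
[u_i]\le1/K_*\qquad\text{on }P(K_*,-1)\cap\{s\le5\}.
\]
On the other hand, $P(K_*,-1)\cap\{s\ge5\}\subset P(2K_*,2)$. On the latter set, Lemma \ref{lem:step} gives $[u_i]\le1/(2K_*)$. So $\G(K_*,-1)$ holds for large $i$, a contradiction.
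\end{proof}

\section{Some concrete situations}\label{section:examples}

We list the consequences of Theorem \ref{th:local} that need no further information on the blow-up limits. They hold in every dimension. We say that a flow is \emph{bounded} if all of its time slices are supported in a fixed ball. For such a flow, $Z(\M)$ is a bounded set.

\begin{corollary}\label{cor:examples}
Let $\M$ be a flow with $\Sigma_s\to\Cy$ with multiplicity one. Then the origin is not of infinite order in any of the following situations.
\begin{enumerate}[a)]
\item The origin is isolated among the singular points at time $0$. More generally, the singular points at time $0$ have zero $k$-dimensional Hausdorff measure near the origin.
\item For every $a>0$, the function $\exp(ae^s)\|u(s)\|_\loc$ is unbounded as $s\to+\infty$.
\item The flow is bounded, and $\Theta(X_z)<\Theta_\Cy+\ve_0$ for every $z\in\rr^k$.
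\end{enumerate}
\end{corollary}

\begin{proof}
Cases a) and b) contradict \eqref{eq:conclusion}. In case c), Corollary \ref{cor:closed} shows that the bounded set $Z(\M)$ is both open and closed in $\rr^k$. Hence it is empty.
\end{proof}

\begin{remark}
Case b) is a gap phenomenon: a rate such as $e^{-s^2}$, which lies between the exponential and the doubly exponential ones, never occurs. No single exponential rate can replace the assumption of infinite order, as the degenerate neckpinches of Angenent and Vel\'azquez, \cite{AV}, show.
\end{remark}

\section{Geometric applications}\label{section:applications}

For a bounded flow, the open set $Z(\M)$ is either empty or has a boundary point. We exclude boundary points in two settings. For surfaces we examine a tangent flow. For mean convex flows we examine a blow-up limit with moving centres.

\subsection{Surfaces in $\rr^3$}

Here $n=2$ and $m=k=1$.

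\begin{theorem}\label{th:surfaces}
Let $\M$ be a bounded flow in $\rr^3$. Assume that every non-empty, self-similarly shrinking blow-up limit of $\M$ is the flow of a smooth, properly embedded shrinker with multiplicity one. Then $Z(\M)=\emptyset$.
\end{theorem}

\begin{proof}
Suppose not. After a translation along the axis, we may assume that $(0,b)\subset Z(\M)$ for some $b>0$, while $0\notin Z(\M)$. Let $\M'=\{\sqrt{-t}\,\Sigma\}$ be a tangent flow at $X_0$, obtained as the limit of rescalings $\M_j$. For large $j$ we have $1\in Z(\M_j)$. By (F2), the density of $\M'$ at $X_1$ is at least $\Theta_\Cy>1$.

Since $\M'$ is self-similar about $X_0$, a tangent flow of $\M'$ at $X_1$ is invariant under translations along the axis; see \cite{W0}. It is a blow-up limit of $\M$. By assumption, it is therefore generated by $\Gamma\times\rr$, where $\Gamma$ is a smooth, properly embedded shrinking curve with multiplicity one. Such a curve is a line or the circle of radius $\sqrt2$, \cite{AL, CM1}. The line has density $1$. Hence the density of $\M'$ at $X_1$ is exactly $\Theta_\Cy$.

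Choose $r>0$ such that $\Theta(X_1,r)<\Theta_\Cy+\ve_0$ for $\M'$. The same inequality holds for $\M_j$ when $j$ is large. By Theorem \ref{th:local} and Remark \ref{rem:limit}, the flow $\M'$ satisfies \eqref{eq:conclusion} about $X_1$, with $\rho=c_0r$. We read this at $z=1$ and $t=-1/y^2$. It says that $\Sigma$ contains the graph of a function $u$ over $\Cy\cap\{y>1/\rho\}$, with
\[
|u|+|\nabla u|+|\nabla^2u|\le e^{-\rho^2y^2}.
\]
By Proposition \ref{prop:end}, $u$ vanishes for large $y$. Shrinkers are real analytic, so $\Cy$ is a connected component of $\Sigma$.

There is no other component $\Sigma'$. To see this, let $\Delta_f=\Delta-\frac12\langle p,\nabla\,\cdot\,\rangle$ be the drift Laplacian of $\Sigma'$. If $\Sigma'$ lies inside $\Cy$, then $\Delta_f|x|^2\ge2-|x|^2>0$. If it lies outside, then $\Delta_f|x|\le|x|^{-1}-|x|/2<0$. Both are impossible: by the area bounds, the left-hand sides have zero integral against $e^{-|p|^2/4}$.

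Thus $\Sigma=\Cy$, and the density of $\M$ at $X_0$ is $\Theta_\Cy$. Corollary \ref{cor:closed} gives $0\in Z(\M)$, a contradiction.
\end{proof}

Consider the flow of a closed embedded surface in $\rr^3$, up to its first singular time. Its self-similar blow-up limits have smooth, embedded support by the work of Ilmanen, \cite{I2}. All of its blow-up limits have multiplicity one by the theorem of Bamler and Kleiner, \cite{BK}. In \cite{BK} the same properties are obtained, at all times, for the innermost and outermost flows through singularities. We conclude the following.

\begin{corollary}\label{cor:surfaces}
The mean curvature flow of a closed embedded surface in $\rr^3$ has no cylindrical singularity of infinite order at its first singular time. The same is true, at every singular time, for its innermost and outermost continuations.
\end{corollary}

\subsection{Mean convex hypersurfaces}

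We call an ancient flow \emph{convex} if, for $t<0$, it is the smooth multiplicity one flow of the boundaries of closed convex sets $\Omega_t$, which have non-empty interior and do not increase with $t$. A self-similar convex flow is a hyperplane, a round sphere or a round cylinder; see \cite{Hu, CM1}.

\begin{theorem}\label{th:convex}
Let $\M$ be a bounded flow in $\rr^{n+1}$. Assume that every blow-up limit of $\M$ which is non-empty for all $t<0$ is convex. Then $Z(\M)=\emptyset$.
\end{theorem}

\begin{proof}
Suppose that $Z(\M)\neq\emptyset$, and let $\M$ be defined on $[-r_0^2,0)$. For $z\in Z(\M)$ put
\[
r(z)=\sup\{r\le r_0:\Theta(X_z,r)\le\Theta_\Cy+\ve_0\}>0 .
\]
By Theorem \ref{th:local}, the distance from $z$ to $\partial Z(\M)$ is at least $c_0r(z)$. So there are points $z_j\in Z(\M)$ with $r(z_j)\to0$. Let $\M'$ be a blow-up limit with centres $X_{z_j}$ and scales $r(z_j)$. By the choice of the scales,
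\begin{equation}\label{eq:excess}
\Theta(X_0,2)\ge\Theta_\Cy+\ve_0\qquad\text{for }\M' .
\end{equation}
By Theorem \ref{th:local} and Remark \ref{rem:limit}, the flow $\M'$ satisfies \eqref{eq:conclusion} with $\rho=c_0/2$. In particular $0\in Z(\M')$, and $\M'=\{\partial\Omega_t\}$ is convex. We show that $\M'$ is the shrinking cylinder, which contradicts \eqref{eq:excess}.\smallskip

\emph{Step 1: $\M'$ lies in a thin tube.} For $t\in(-\rho^2,0)$ put $R=\sqrt{-2mt}$ and $\delta=\sqrt{-t}\,e^{-\rho^2/|t|}$. By \eqref{eq:conclusion} and convexity, for $|z|<\rho$ the slice $\{x:(x,z)\in\Omega_t\}$ lies between the balls of radii $R-\delta$ and $R+\delta$. Let $(x,z)\in\Omega_t$ be arbitrary, with $x\ne0$. Join it by a segment to the point $\big((R-\delta)x/|x|,0\big)\in\Omega_t$. Looking at the point of this segment with parameter $\vartheta=\rho/(\rho+|z|)$, we find $(1-\vartheta)(R-\delta)+\vartheta|x|\le R+\delta$. Hence
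\[
|x|\le R+2\delta\,(1+|z|/\rho)\qquad\text{on }\Omega_t .
\]
Consequently, every tangent flow of $\M'$ at a point $X_z$ is supported in $\{|x|\le\sqrt{-2mt}\}$.\smallskip

\emph{Step 2: $\M'$ splits.} Let $z$ belong to the closure of $Z(\M')$. A tangent flow at $X_z$ is non-empty by (F2), and it is convex and self-similar. It cannot be a hyperplane, by Step 1. So it is generated by a rotated copy of $\sph^{m'}(\sqrt{2m'})\times\rr^{n-m'}$. By Step 1, its Euclidean factor lies in the axis, which gives $m'\ge m$. Its radius is at most $\sqrt{2m}$, which gives $m'\le m$. Hence the density at $X_z$ is $\Theta_\Cy$.

By Corollary \ref{cor:closed}, the set $Z(\M')$ is open and closed, so it is all of $\rr^k$. Each point of the axis then belongs to $\Omega_t$ for $t$ close to $0$, and therefore for all $t<0$. A closed convex set containing the axis is invariant under translations along it. Thus $u$ does not depend on $y$.\smallskip

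\emph{Step 3: the cross section is round.} This is the compact case of the problem, \cite{St}. We recall the argument of Agmon and Nirenberg, \cite{AN}. Let $(s_1,+\infty)$ be the largest half-line on which $\Sigma_s$ is a graph over $\Cy$ with $[u]\le1$. Put $A=2-L\ge1$ and $f=\partial_su-Lu$. By \eqref{eq:ineq} and \eqref{eq:conclusion},
\[
\|f\|^2\le q^2\langle Au,u\rangle,
\]
where $q(s)$ is bounded and square integrable at $+\infty$. As long as $u(s)\ne0$, the quotient $Q=\langle Au,u\rangle/\|u\|^2$ satisfies
\[
Q'=\frac{-2\|(A-Q)u\|^2+2\langle(A-Q)u,f\rangle}{\|u\|^2}\le\frac{q^2}2\,Q,\qquad
(\log\|u\|)'\ge-Q-q\sqrt Q .
\]
If $u(s_0)\ne0$ for some $s_0>s_1$, then $Q$ stays bounded and $\|u(s)\|$ decays at most exponentially. This contradicts \eqref{eq:conclusion}. So $u\equiv0$ on $(s_1,+\infty)$. If $s_1$ were finite, the smooth convex flow $\M'$ would still be a small graph shortly before $s_1$. Hence $s_1=-\infty$, and $\M'$ is the shrinking cylinder.
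\end{proof}

The level set flow of a smooth, closed, mean convex hypersurface is a flow in the sense of Section \ref{section:notation}. Its blow-up limits have multiplicity one, are convex, and are smooth until they become extinct. This is due to White, \cite{W1, W3}; see also Haslhofer and Kleiner, \cite[Theorem 1.14]{HK}.

\begin{corollary}\label{cor:meanconvex}
The flow of a smooth, closed, mean convex hypersurface in $\rr^{n+1}$ has no cylindrical singularity of infinite order, at any singular time and for any $1\le k\le n-1$.
\end{corollary}

Equivalently, strong unique continuation holds for the degenerate elliptic equation of the arrival time. The case $m=n$ of the next statement is the theorem of Strehlke, \cite{St}.

\begin{corollary}
Let $U$ be the arrival time function of a bounded, smooth, mean convex domain $\Omega\subset\rr^{n+1}$. Let $1\le m\le n$, and write $p=(x,z)\in\rr^{m+1}\times\rr^{n-m}$. Suppose that $0\in\Omega$ and that
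\[
U(p)=U(0)-\frac{|x|^2}{2m}+\CO(|p|^j)\quad\text{as }p\to0,\qquad\text{for every }j .
\]
Then $m=n$ and $\Omega$ is a ball.
\end{corollary}

\begin{proof}
Assume $m<n$, and translate time so that $U(0)=0$. The flow at time $t$ is supported in $\{U=t\}$. On any compact set, the support of $\Sigma_s$ therefore satisfies $|x|^2-2m=\CO(e^{s-js/2})$ for every $j$. Tangent flows at the origin are non-empty and have multiplicity one, so $\Sigma_s\to\Cy$. The origin is then a singularity of infinite order, against Corollary \ref{cor:meanconvex}.
\end{proof}

\begin{remark}
According to the preprint \cite{BL} of Bamler and Lai, blow-up limits are convex near every multiplicity one cylindrical singularity. Granting this, Theorem \ref{th:convex} also covers bounded flows whose singularities are all spherical or cylindrical. For an arbitrary closed hypersurface with $n\ge3$, we do not know whether a disc of singularities of infinite order can end at a singularity of some other kind.
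\end{remark}

\end{document}
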